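\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=(\alph*)}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[maintheorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
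\DeclareMathOperator{\SL}{SL}

\title{Griffiths groups of weight five from Fano surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given any two elliptic curves $E$ and $E'$ over an algebraically closed subfield of $\CC$, we show that the Griffiths group of the motive $\Sym^3h^1(E)\otimes\Sym^2h^1(E')$ has infinite rank. The cycles come from Fano surfaces of cubic threefolds with tetrahedral symmetry, and they are detected by a sum of determinants attached to the Segre cubic.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety. Its Griffiths group consists of the homologically trivial cycles modulo algebraic equivalence. Nori showed in \cite{Nor} that this group has infinite rank for a very general abelian threefold, by moving the Ceresa cycle around an isogeny class. The conjectures of Beilinson and Bloch lead one to expect many such classes on products of elliptic curves over $\overline\QQ$, in motives of every odd weight greater than one. The difficulty is to construct them.

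In weight three, the Ceresa cycle is again available. Buhler, Schoen and Top use it in \cite{BST} to study $\Sym^3h^1(E)$, and Shnidman and Sweeting prove that the Griffiths group of $E^3_{\overline\QQ}$ has infinite rank for most Legendre curves over $\QQ$ \cite[Theorem~C]{SS}. In weight five, the natural candidate is the cycle $F-F^-$, where $F$ is the Fano surface of a cubic threefold. For a very general cubic, it is not algebraically trivial \cite{vdGK}, and Collino, Naranjo and Pirola show that it is not even homologous to zero on a divisor \cite[Theorem~1.1]{CNP}. These results do not apply to special families of cubics. In the present paper, we treat the family with an action of $A_4$, whose intermediate Jacobians are isogenous to products $E^3\times E'^2$; for the special subvarieties defined by such families, see \cite{vGY,Har}.

The signed permutations of the factors of $E^3$ and of $E'^2$ act on $E^3\times E'^2$. We write $\Sym^3h^1(E)\otimes\Sym^2h^1(E')$ for the motive cut out by the determinant character of this group. Our main result is the following.

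\begin{maintheorem}\label{thm:A}
Let $E$ and $E'$ be elliptic curves over an algebraically closed field $k\subset\CC$. Then the Griffiths group of $\Sym^3h^1(E)\otimes\Sym^2h^1(E')$ has infinite rank. More precisely, this motive carries an infinite sequence of homologically trivial $2$-cycles defined over $k$, no nontrivial linear combination of which is homologous to zero on a divisor of $E^3\times E'^2$.
\end{maintheorem}

\noindent There is no hypothesis on the curves: they may be defined over $\overline\QQ$, be isogenous, or have complex multiplication. The exponents $3$ and $2$ are not an accident of the construction. Every other way of writing $5$ as a sum of two or more positive integers has a part equal to $1$, and for the corresponding very general products, Proposition~\ref{prop:vanishing} says that the holomorphic $5$-form detects no cycles.

Keast and Kerr pose in \cite{KK} the problem of realizing normal functions over locally symmetric varieties by algebraic cycles. The realizations that they discuss have Hodge level three. Ours has level five and lives over a product of two upper half-planes; its restriction to the diagonal is the entry $(\mathrm{III}_1,5\omega_1)$ of their list. We do not know how to go further.

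\begin{question}
Does Theorem~\ref{thm:A} hold for $\Sym^{n+1}h^1(E)\otimes\Sym^nh^1(E')$ when $n\geq3$?
\end{question}

The proof has two parts. First, we compute the monodromy of $F-F^-$ around the Segre cubic as a sum of $5\times5$ determinants, defined modulo minors of the monodromy operator. This is a two-dimensional analogue of the tropical Ceresa period of Zharkov \cite{Zha} and Ritter \cite{Rit}, and of the finite monodromy invariants of curves in \cite{CEL,SS}. The vanishing cycles that enter form the matroid $R_{10}$, as observed by Gwena \cite{Gwe}. Second, Theorem~\ref{thm:criterion} converts one nontrivial family of cycles into infinite rank for \emph{every} elliptic curve. Here we combine Nori's use of isogenies with a Galois-theoretic bound on torsion in the manner of Schoen \cite{Sch}, and with a divided-difference argument like the one in D\"orge's proof of Hilbert's irreducibility theorem.

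\subsection*{Outline}
Section~\ref{sec:background} collects what we need about cycles, Galois images and cubic threefolds. In Section~\ref{sec:period}, we introduce the symmetric cubics and the period of the Fano cycle, and we reduce its nontriviality to a statement about monodromy. That statement is proved in Section~\ref{sec:segre}. In Section~\ref{sec:rank}, we establish the criterion for infinite rank and deduce Theorem~\ref{thm:A}.

\section{Background}\label{sec:background}

\subsection{Cycles homologous to zero on a divisor}

Let $X$ be a complex abelian variety of dimension $2r+1\geq3$. Let $\cN(X)$ be the space of $r$-cycles $Z$ with rational coefficients such that $[Z]=0$ in $H_{2r}(D,\QQ)$ for some Zariski closed set $D\subsetneq X$ containing the support $|Z|$. We write $\cG(X)$ for the space of homologically trivial $r$-cycles modulo $\cN(X)$. An algebraic equivalence sweeps out a set of dimension at most $r+1$, so $\cG(X)$ is a quotient of the rational Griffiths group.

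An isogeny $\phi$ induces an injection $\phi_*$ on $\cG$. Indeed, $\phi_*$ and $\phi^*$ preserve $\cN$, and $\phi^*\phi_*Z$ is a sum of translates of $Z$. Since $\cN(X)$ can also be defined by \'etale homology, it is stable under $\Aut(\CC/K)$ for any field of definition $K$ of $X$.

\subsection{Periods}\label{sec:periods}

Put $H_\ZZ(X)=H_{2r+1}(X,\ZZ)$, and likewise for other coefficients. Suppose that $Z=\partial\Sigma$ for an integral chain $\Sigma$. Integrating translation-invariant forms over $\Sigma$ defines an element $\nu(\Sigma)\in H_\RR(X)$, whose class modulo $H_\ZZ(X)$ is the Abel--Jacobi invariant of $Z$. Given a nonzero holomorphic top form $\Omega$, we call
\[
\Phi=\int_\Sigma\Omega
\]
a \emph{period} of $Z$. In a family, the Abel--Jacobi invariant is holomorphic and satisfies Griffiths transversality \cite[Chapter~7]{Voi}. In particular, $\Phi$ is holomorphic and $\nu(\Sigma)$ is real-analytic.

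Let $C(X)\subset H_\QQ(X)$ be the sum of the images of $H_{2r+1}(D,\QQ)$ over all closed $D\subsetneq X$. It is a sub-Hodge structure, it is preserved by isogenies, and it is killed by $\Omega$. We write $TX$ for the adelic Tate module.

\begin{lemma}\label{lem:torsion}
Let $Z=\partial\Sigma$ be an integral cycle in $\cN(X)$. Suppose that $\sigma\in\Aut(\CC)$ fixes a field of definition of $X$ and $Z$, and that it acts on $TX$ by a scalar $u\in\hat\ZZ^\times$. Then the image of $\nu(\Sigma)$ in $H_\RR(X)/(C(X)_\RR+H_\ZZ(X))$ is a torsion element killed by $u-1$.
\end{lemma}

\begin{proof}
Choose a rational chain $\Sigma'$ with boundary $Z$ in a closed set $D\subsetneq X$. The image of $H_{2r+1}(D,|Z|;\QQ)$ in $H_{2r+1}(X,|Z|;\QQ)/C(X)$ is a mixed Hodge substructure that injects into $H_{2r}(|Z|,\QQ)$, so it has type $(-r,-r)$. Hence the invariant forms in $F^{r+1}\cap C(X)^\perp$ integrate to zero over $\Sigma'$. These forms and their conjugates span $C(X)^\perp$, so $\nu(\Sigma')\in C(X)_\RR$. The element in question is therefore the class of $\Sigma-\Sigma'$ in $H_\QQ(X)/(C(X)+H_\ZZ(X))$.

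This class does not depend on $\Sigma$, $\Sigma'$ or $D$. It can be formed in the same way in \'etale homology twisted by $-r$, where the fundamental class of $Z$ is $\sigma$-invariant. Thus it is fixed by $\sigma$. By the Weil pairing, $\sigma$ acts on $\hat\ZZ(1)$ by $u^2$, so it acts on $(\bigwedge^{2r+1}TX)(-r)$ by $u$.
\end{proof}

The next statement is a standard consequence of transversality. It is not used in the proof of Theorem~\ref{thm:A}.

\begin{proposition}\label{prop:vanishing}
Let $Y$ be an abelian fourfold over an algebraically closed field $k\subset\CC$, and let $E$ be a complex elliptic curve with $j(E)\notin k$. Then every period of a homologically trivial $2$-cycle on $E\times Y$ is the integral of $\Omega$ over a class in $H_5(E\times Y,\QQ)$.
\end{proposition}

\begin{proof}
Spread out $E$ and the cycle over a smooth connected $k$-variety, and let $\eta$ be a holomorphic $4$-form on $Y$. For a flat class $\alpha\in H^1(E,\CC)$, the class $\alpha\wedge\eta$ is a flat section of $F^4$. By transversality, $\int_\Sigma\alpha\wedge\eta$ is locally constant. We obtain a flat vector $\xi\in H_1(E,\CC)$ such that $(\gamma-1)\xi\in H_1(E,\ZZ)\otimes\eta(H_4(Y,\ZZ))$ for every monodromy operator $\gamma$. The monodromy group has finite index in $\SL_2(\ZZ)$, so we may choose $\gamma$ with $\gamma-1$ invertible over $\QQ$.
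\end{proof}

\subsection{Galois images}

We use two theorems of Serre.

\begin{theorem}\label{thm:serre}
Let $K\subset\CC$ be a finitely generated field.
\begin{enumerate}
\item For an abelian variety $X$ over $K$, there is an integer $c\geq1$ such that the image of $\Aut(\CC/K)$ in $\Aut(TX)$ contains the scalar $u^c$ for every $u\in\hat\ZZ^\times$.
\item For an elliptic curve $E$ over $K$, there are infinitely many primes $p$ such that, for every $l$, the group $\Aut(\CC/K)$ acts transitively on the sublattices of $T_pE$ with cyclic quotient of order $p^l$.
\end{enumerate}
\end{theorem}

Both statements reduce to number fields by specialization. For (a), see \cite{Win}. Part (b) follows from \cite{Ser}: for large $p$, the image is $\mathrm{GL}_2(\ZZ_p)$ if $E$ has no complex multiplication, and otherwise it contains a Cartan subgroup, which is nonsplit when $p$ is inert.

\subsection{Fano surfaces}\label{sec:fano}

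We recall the following from \cite{CG}. The lines on a smooth cubic threefold form a smooth surface $F$. Its Albanese variety $J$ is the intermediate Jacobian of the cubic, a principally polarized abelian fivefold, and $J$ determines the cubic. If $\vartheta\in\bigwedge^2H_1(J,\ZZ)$ is dual to the polarization, then
\begin{equation}\label{eq:class}
[F]=\tfrac12\,\vartheta\wedge\vartheta\in H_4(J,\ZZ).
\end{equation}
A choice of basepoint maps $F$ to $J$ and defines the homologically trivial \emph{Fano cycle} $F-F^-$, where $F^-=[-1]_*F$.

\subsection{The Segre cubic}\label{sec:config}

Let $W\subset\QQ^6$ be the hyperplane $\sum x_i=0$. The Segre cubic in $\mathbb{P}(W_\CC)$ has equation $g_0=\sum x_i^3$. Its singular points are ten nodes, the permutations of $(1:1:1:-1:-1:-1)$, no three of which are collinear. It contains fifteen planes, all defined over $\QQ$; see \cite[Section~9.4.4]{Dol}.

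The outer automorphism of $S_6$ lets us label this configuration by a second set $\Xi$ of six elements. The nodes correspond to the partitions $I\mid I^c$ of $\Xi$ into two triples, and the planes $\Pi_{ab}$ to the pairs $\{a,b\}\subset\Xi$. The plane $\Pi_{ab}$ contains the node $I\mid I^c$ exactly when $\{a,b\}$ lies in $I$ or in $I^c$. Any two nodes can be written as $abc\mid def$ and $abd\mid cef$, and the line joining them is $\Pi_{ab}\cap\Pi_{ef}$.

\section{The period of the Fano cycle}\label{sec:period}

\subsection{An icosahedral pencil}

Index the six coordinates by $\ZZ/3\times\{\pm\}$. Call a triple of indices a \emph{block} if it has the form $\{(i,+),(i,-),(i+1,\pm)\}$, or if it contains one index for each $i$ and has an even number of minus signs. The ten blocks form the unique $2$-$(6,3,2)$ design. Its automorphism group $G\cong A_5$ is doubly transitive on indices and transitive on blocks. In particular, $W$ is an absolutely irreducible representation of $G$. Define
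\[
g_1=\sum_{\text{blocks}}x_ix_jx_l-\sum_{\text{other triples}}x_ix_jx_l,
\]
and let $X_t$ be the cubic $g_0+tg_1=0$. The polynomial $g_1$ takes the values $\pm8$ at the nodes of $X_0$, so $X_t$ is smooth for small $t\neq0$. Let $B\subset\CC$ be the set of all $t$ for which $X_t$ is smooth.

By Griffiths' residue description, $H^{2,1}(X_t)\cong W_\CC$ as a representation of $G$. Hence
\[
H_1(J_t,\QQ)=W\otimes H_t
\]
for a polarized variation of Hodge structure $H$ of rank two on $B$.

\begin{lemma}\label{lem:minus}
The monodromy group of $H$ contains $-1$.
\end{lemma}

\begin{proof}
Let $\omega=e^{2\pi\sqrt{-1}/3}$. Introduce coordinates by $x_{i,\pm}=\omega^iy+\omega^{-i}z\pm v_i$, and put $q_\pm=\sum_i\omega^{\pm i}v_i^2$. Then
\begin{equation}\label{eq:pencil}
\begin{split}
g_0&=6(y^3+z^3)+6(yq_++zq_-),\\
g_1&=\sqrt{-3}\,\bigl(6(y^3-z^3)-2(yq_+-zq_-)\bigr)+8v_0v_1v_2.
\end{split}
\end{equation}
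At $t=-1/\sqrt{-3}$, the equation of $X_t$ is $12z^3+8yq_++4zq_-+8tv_0v_1v_2$. It has an $A_2$ singularity at the point $z=v_0=v_1=v_2=0$, where $g_1\neq0$. The Milnor monodromy of a threefold $A_2$ singularity has the eigenvalue $-\omega$. The $(-\omega)$-part of the nearby cycle complex is supported on the singular locus, so this isolated point contributes a direct summand to it. Thus $-\omega$ is an eigenvalue of the local monodromy on $H^3$. The corresponding element of $\SL(H_t)$ has order six, and its cube is $-1$.
\end{proof}

\subsection{The monodromy cocycle}\label{sec:cocycle}

A linear form $\ell$ on $H_{t,\CC}$ gives a map $1\otimes\ell\colon H_1(J_t,\CC)\to W_\CC$, whose determinant is a class in $H^5(J_t,\CC)$. These classes span a local system $V\cong\Sym^5H_\CC^\vee$. Locally on $B$, choose an oriented basis of $H$ and let $\tau$ be the corresponding period ratio. Then $\ell=(1,\tau)$ gives a holomorphic $5$-form $\Omega\in V$. The pairings of $\Omega$ with flat sections of $V^\vee$ are exactly the polynomials in $\tau$ of degree at most five.

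Let $L\subset V^\vee$ be the image of $H_5(J_t,\ZZ)$. If $\partial\Sigma=F_t-F_t^-$, then the image of $\nu(\Sigma)$ in $V^\vee/L$ does not depend on the basepoint. Indeed, translating $F_t$ by $x$ changes $\nu(\Sigma)$ by $\pm2x\wedge[F_t]$. Since $\bigwedge^2W$ has no $G$-invariants, each map $1\otimes\ell$ kills $\vartheta$, and hence kills $[F_t]$ by \eqref{eq:class}. We therefore have a section of $V^\vee/L$ over all of $B$. Continuing a local lift of it along a loop $\gamma$ changes the lift by an element $\kappa(\gamma)\in L$. A different lift changes $\kappa(\gamma)$ by an element of $(\gamma-1)L$.

\begin{proposition}\label{prop:segre}
Let $\gamma_0$ be a small loop around $t=0$, and let $T$ be its monodromy. Then $T$ has infinite order, and $2\kappa(\gamma_0)\notin(T-1)L$.
\end{proposition}

We postpone the proof to Section~\ref{sec:segre}.

\begin{corollary}\label{cor:pencil}
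The function $\tau$ is nonconstant, and the period $\Phi$ of $F_t-F_t^-$ is not a polynomial in $\tau$ of degree at most five.
\end{corollary}

\begin{proof}
If $\tau$ were constant, then the monodromy group would be finite. It follows that the values of $\Omega$ on any open set span $V$. Suppose that $\Phi=\langle\Omega,\xi\rangle$ for a flat local section $\xi$ of $V^\vee$. Continuing this identity along a loop $\gamma$ gives $\kappa(\gamma)=(\gamma-1)\xi$. By Lemma~\ref{lem:minus}, some loop acts on $V^\vee$ by $-1$, so $2\xi\in L$. Then $2\kappa(\gamma_0)\in(T-1)L$, contradicting Proposition~\ref{prop:segre}.
\end{proof}

\subsection{A tetrahedral family}

\begin{proposition}\label{prop:family}
There are a smooth connected surface $S$ over $\overline\QQ$, elliptic schemes $\cE$ and $\cE'$ over $S$, and a family $\cZ$ of homologically trivial $2$-cycles on $\cE^3\times_S\cE'^2$ with the following properties.
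\begin{enumerate}
\item The map $S\to\mathbb{A}^2$ given by the two $j$-invariants is \'etale.
\item Each $\cZ_s$ lies in the summand $\Sym^3h^1(\cE_s)\otimes\Sym^2h^1(\cE'_s)$.
\item Locally write $\cE_s=\CC/(\ZZ+\ZZ\tau)$ and $\cE_s'=\CC/(\ZZ+\ZZ\tau')$, and let $\Phi$ be a period of $\cZ_s$ for the form $dz_1\wedge\dots\wedge dz_5$. Then $\partial_\tau^4\Phi$ and $\partial_{\tau'}^3\Phi$ are not both identically zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G'\cong A_4$ be the subgroup of $G$ generated by the shift $i\mapsto i+1$ and the even sign changes of the $v_i$. Under $G'$, we have $W=W_3\oplus W_2$, with coordinates $(v_0,v_1,v_2)$ and $(y,z)$. Consider the smooth members of the $G'$-invariant family $g_0+tg_1+t'y^3$. By \eqref{eq:pencil}, they have the form
\[
c_1y^3+c_2z^3+c_3yq_++c_4zq_-+c_5v_0v_1v_2.
\]
The centralizer of $G'$ in $\mathrm{GL}(W_\CC)$ rescales $y$, $z$ and $v$, and so it preserves $c_1c_5^2/c_3^3$ and $c_2c_5^2/c_4^3$. The second of these is a nonconstant function of $t$ alone, while the first depends on $t'$. Since smooth cubics have finite automorphism groups, the family has two moduli.

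The fixed locus of $G'$ in the Siegel space is a connected manifold of dimension $\dim(\Sym^2W)^{G'}=2$. Hence it consists of the Hodge structures $W_3\otimes H_\tau\oplus W_2\otimes H_{\tau'}$, where $H_\tau$ has period ratio $\tau$. By the Torelli theorem, $\tau$ and $\tau'$ are independent functions on the universal cover of our family. The pencil $t'=0$ lies in the diagonal $\tau=\tau'$. By Corollary~\ref{cor:pencil} and analytic continuation, the period of the Fano cycle does not agree on any open set with a polynomial of bidegree at most $(3,2)$ in $(\tau,\tau')$.

After a generically finite base change defined over $\overline\QQ$, the Fano surfaces acquire a section, and the intermediate Jacobians acquire an isogeny to a product $\cE^3\times\cE'^2$. Shrink the base so that (a) holds. Push forward the Fano cycle, and apply $\sum_w\det(w)\,w_*$, where $w$ runs over the signed permutations. This gives (b). It also gives (c), since $w^*\Omega=\det(w)\Omega$, and since a rational change of homology bases preserves the polynomials of bidegree at most $(3,2)$.
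\end{proof}

\section{Computation at the Segre cubic}\label{sec:segre}

\subsection{Local structure of the Fano scheme}

Let $\cF$ be the scheme of lines on the fibers $X_t$, for $t$ in a small disc. We regard the dual plane $\Pi_{ab}^\vee$ as a subvariety of the central fiber. Let $D_I=D_{I^c}$ be the curve of lines through the node $I\mid I^c$. It is the intersection of a smooth quadric and a cubic in $\mathbb{P}^3$, and it contains six pencils, one for each plane through the node. Hence it is their reduced union. By Section~\ref{sec:config}, each pencil coming from a pair in $I$ meets each pencil coming from a pair in $I^c$. The two sets of pencils therefore lie in opposite rulings, and $D_I$ is connected. Its singular points are the lines to the nine other nodes.

\begin{lemma}\label{lem:local}
Let $\ell$ be a line on $X_0$. If $\ell$ contains no node, then $t$ is a submersion on $\cF$ at $\ell$. If $\ell$ contains one or two nodes, then $\cF$ is analytically isomorphic near $\ell$ to
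\[
\{xx'=t\}\times\CC\qquad\text{or}\qquad\{xx'=ww'=t\},
\]
respectively. The lines through the first node are given by $x=x'=0$, and those through the second by $w=w'=0$.
\end{lemma}

\begin{proof}
In the first case, the normal bundle of $\ell$ has degree zero and embeds in $\mathcal{O}(1)^3$, so its $H^1$ vanishes. Otherwise, let $\ell$ be spanned by a node $p$ and another point $p'$. Nearby lines are spanned by $p+\alpha$ and $p'+\beta$, with $\alpha$ and $\beta$ in a complementary space $\CC^3$. The equations $c_0,\dots,c_3$ of $\cF$ are the coefficients of the restriction of $g_0+tg_1$ to this line. Write $g_0(p+\xi)=q(\xi)+g_0(\xi)$ for $\xi\in\CC p'\oplus\CC^3$, where $q$ is a nondegenerate quadratic form and $q(p')=0$. Then
\[
c_0=q(\alpha)+g_0(\alpha)+tg_1(p+\alpha),\qquad c_1\equiv2q(\alpha,p'+\beta)\pmod{(\alpha)^2+(t)}.
\]
Choose coordinates with $\alpha_1=q(\alpha,p')$. The form $q$ is nondegenerate on $\{\alpha_1=0\}\cong p'^\perp/p'$. The equation $c_1=0$ expresses $\alpha_1$ as an element of the ideal $(\alpha_2,\alpha_3,t)$ with no linear term in $\alpha_2,\alpha_3$. Since $g_1(p)\neq0$, the Morse lemma with parameters turns $c_0=0$ into $t=xx'$, where $x$ and $x'$ generate the ideal $(\alpha_2,\alpha_3)$.

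If $\ell$ contains no other node, then it is a smooth point of $D_I$, so $c_2$ and $c_3$ eliminate two of the coordinates $\beta_i$. If it does, we take $p'$ to be that node, solve $c_1=c_2=0$ together, and treat $c_3$ in the same way as $c_0$.
\end{proof}

At the line $\Pi_{ab}\cap\Pi_{ef}$, the surfaces $\Pi_{ab}^\vee$ and $\Pi_{ef}^\vee$ meet in a single point. They are therefore opposite to each other among the four local components of the central fiber. It follows that, all along $D_I$, we can name the local coordinates $x_I$ and $x_{I^c}$ so that $x_Ix_{I^c}=t$, and so that $x_I$ vanishes identically on $\Pi_{ab}^\vee$ exactly when $\{a,b\}\subset I^c$. Two local choices of $x_I$ differ by a unit.

\subsection{Vanishing cycles}

Fix a small $t_0>0$. Let $M\subset\cF$ be the closed $5$-manifold over the circle $t=t_0e^{2\pi\sqrt{-1}\theta}$, and let $F$ and $J$ be the fibers at $\theta=0$. Let $\Pi_{ab}^\circ$ be the complement in $\Pi_{ab}^\vee$ of a small neighborhood of the four pencils through the nodes. By Lemma~\ref{lem:local}, it extends to a copy of $\Pi_{ab}^\circ\times S^1$ in $M$. We write $\gamma_{ab}$ for a loop $\{\mathrm{pt}\}\times S^1$ in this copy.

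Let $n_I\in H_1(J,\ZZ)$ be the class of a loop in a chart on which $x_I$ turns once positively, while $t$ and the coordinates other than $x_{I^c}$ stay fixed. It does not depend on the chart, because $D_I$ is connected. It is represented by a meridian in $\Pi_{ab}^\circ$ for any $\{a,b\}\subset I$, so it is fixed by $T$. The meridians of four lines in a projective plane sum to zero, which gives
\begin{equation}\label{eq:relations}
n_{I^c}=-n_I,\qquad\sum_{c\neq a,b}n_{abc}=0.
\end{equation}

Identify $\Xi$ with $\{\infty\}\cup\ZZ/5$. The ten nodes are represented by the triples
\[
U_i=\{\infty,i-1,i+1\},\qquad R_i=\{\infty,i-2,i+2\}\qquad(i\in\ZZ/5).
\]
Put $\epsilon_i=n_{U_i}$ and $n_i=n_{R_i}$. Taking $\{a,b\}=\{i-1,i+1\}$ in \eqref{eq:relations}, we find
\begin{equation}\label{eq:n}
n_i=\epsilon_i-\epsilon_{i-1}-\epsilon_{i+1}.
\end{equation}

\subsection{A map to a real torus}\label{sec:rho}

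Using a partition of unity, choose a function $r_i$ near $D_{R_i}$ that is locally a positive smooth multiple of $|x_{R_i}|$, and that equals $|x_{R_i}|$ in fixed charts around the lines through two nodes. Let $\rho_i$ be a smooth nondecreasing function of $r_i$ that equals $0$ for $r_i\leq t_0^{2/3}$, equals $1$ for $r_i\geq t_0^{1/3}$, and has positive derivative in between. For small $t_0$, it takes nonintegral values on $M$ only very close to $D_{R_i}$. Extending by zero, we obtain a smooth map
\[
\rho=(\rho_0,\dots,\rho_4)\colon M\to(\RR/\ZZ)^5.
\]
It vanishes on each $\Pi_{ab}^\circ\times S^1$. Two coordinates $\rho_i$ and $\rho_j$ are both nonzero only in the chart at the line joining the corresponding nodes. Thus the image of $\rho$ lies in the $2$-skeleton of the torus.

Let $\delta_I\in\ZZ^5$ be the $i$-th basis vector if $I=R_i$, its negative if $I=R_i^c$, and zero otherwise. Write $\Xi=\{a,b,c,d,e,f\}$. Along a path in $F$ that crosses a chart from $\Pi_{ab}^\circ$ to $\Pi_{ef}^\circ$, the increment of $\rho$ is $-\delta_{abc}-\delta_{abd}$. Along a path from $\Pi^\circ_{bc}$ through $\Pi^\circ_{ef}$ to $\Pi^\circ_{bd}$, it is therefore $\delta_{abd}-\delta_{abc}$. Take $(b,c,d)=(\infty,4,3)$, and follow the path with $a=2$ by the reverse of the path with $a=1$. This gives a loop with increment
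\begin{equation}\label{eq:loop}
\delta_{R_0}+\delta_{U_0}-\delta_{U_2}-\delta_{U_3}=\delta_{R_0}.
\end{equation}
Shifting the indices, we see that $\rho_*\colon H_1(J,\ZZ)\to\ZZ^5$ is surjective. Its kernel $N$ contains all the $n_I$.

\begin{lemma}\label{lem:basis}
The classes $\epsilon_i$ form a basis of $N$, and there is a $G$-equivariant projection $\lambda\colon H_1(J,\ZZ[\frac12])\to N[\frac12]$.
\end{lemma}

\begin{proof}
Let $n_i^*$ be the contraction of $\vartheta$ with $[d\rho_i]$. The contraction of $[F]$ with $[d\rho_i]\wedge[d\rho_j]$ is the class of a regular fiber of $(\rho_i,\rho_j)$, which is a $2$-torus of class $\pm n_i\wedge n_j$. By \eqref{eq:class}, the same contraction equals
\[
\pm\vartheta(d\rho_i,d\rho_j)\,\vartheta\pm n_i^*\wedge n_j^*.
\]
Since $\vartheta$ has rank ten, $\vartheta(d\rho_i,d\rho_j)=0$. As $\vartheta$ is unimodular, the $n_i^*$ then form a basis of $N$. Moreover, $n_i\wedge n_j=\pm n_i^*\wedge n_j^*$ for all $i\neq j$, which forces $n_i=\pm n_i^*$. The first claim now follows from \eqref{eq:n}.

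The pencil, the planes and the nodes are real. Hence complex conjugation acts on $H_1(J,\ZZ)$, commutes with $G$, and reverses the meridians $n_I$. Each of its eigenspaces has rank five, so $N$ is the $(-1)$-eigenlattice. We take $\lambda$ to be the projection along the other eigenspace.
\end{proof}

\subsection{The monodromy operator}

The operator $T$ fixes $N$, and $\rho_*T=\rho_*$ because $\rho$ is defined on all of $M$. Thus $T=1+Q\rho_*$ for some $Q\colon\ZZ^5\to N$. Put $Q_i=Q\delta_{R_i}$. The family of Albanese varieties over the circle is the mapping torus
\[
\cJ=([0,1]\times J)/\bigl((1,x)\sim(0,Tx)\bigr).
\]
The homomorphism $\rho_*$ induces a map $\bar\rho\colon\cJ\to(\RR/\ZZ)^5$. The $N_\RR$-valued $1$-form
\[
A=d\lambda+\theta\,Q\,d\bar\rho
\]
is well defined on $\cJ$, and $dA=d\theta\wedge Q\,d\bar\rho$.

Use one of the loops $\gamma_{ab}$ as a family of basepoints to define the Albanese map $M\to\cJ$. Its composite with $\bar\rho$ agrees with $\rho$ on $H_1(M,\ZZ)$, and so it is homotopic to $\rho$. Lifting the homotopy, we deform the Albanese map over $S^1$ to a smooth map $\iota\colon M\to\cJ$ with $\bar\rho\,\iota=\rho$. Define
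\[
P_{ab}=\int_{\gamma_{ab}}\iota^*A\in N_\RR.
\]
This does not depend on the choice of $\gamma_{ab}$, since $\iota^*A$ is closed on $\Pi_{ab}^\circ\times S^1$.

\begin{lemma}\label{lem:positions}
We have $Q_i=\sum_j\epsilon_j-3\epsilon_i$. Moreover, there is a vector $P\in N_\RR$ such that, for all $i$,
\[
P_{i-2,i+2}=P-n_i-Q_i,\qquad P_{\infty,i}=P-\epsilon_{i-1}-\epsilon_i-\epsilon_{i+1}.
\]
\end{lemma}

\begin{proof}
Put $w_I=n_I+Q\delta_I$, so that $w_{I^c}=-w_I$, $w_{U_i}=\epsilon_i$ and $w_{R_i}=n_i+Q_i$. In the chart at $\Pi_{ab}\cap\Pi_{ef}$, consider the loop $\gamma$ on which $\theta$ turns once while $x_{abc}$ and $x_{abd}$ stay fixed. Near $\Pi_{ab}^\circ$, it represents $\gamma_{ab}$. As we slide it across the chart, Stokes' theorem shows that $\int_\gamma\iota^*A$ changes by $-Q$ applied to the increment of $\rho$. Near $\Pi_{ef}^\circ$, we have $\gamma_{ef}=\gamma+n_{abc}+n_{abd}$, because $\gamma_{ef}$ keeps $t/x_{abc}$ and $t/x_{abd}$ fixed. Hence
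\begin{equation}\label{eq:step}
P_{ef}-P_{ab}=w_{abc}+w_{abd}.
\end{equation}
Applying this twice gives $P_{bd}-P_{bc}=w_{abc}-w_{abd}$.

Going around the loop of \eqref{eq:loop}, we obtain $w_{R_0}=\epsilon_2+\epsilon_3-\epsilon_0$. Together with \eqref{eq:n}, this determines $Q_0$. Taking $a=\infty$, we see that $P=P_{bc}+w_{\infty bc}$ is the same for all pairs $\{b,c\}\subset\ZZ/5$. In particular, $P_{23}=P-n_0-Q_0$ and $P_{14}=P-\epsilon_0$. Finally, \eqref{eq:step} gives $P_{\infty0}-P_{14}=w_{124}+w_{134}=-\epsilon_4-\epsilon_1$. The other formulas follow by shifting the indices.
\end{proof}

\subsection{The determinant}

Identify $\bigwedge^5N$ with $\ZZ$ using the basis $\epsilon_0,\dots,\epsilon_4$. Define invariant $5$-forms $\psi_l$ on $J$ by
\[
\det(\lambda+sQ\rho_*)=\sum_{l=0}^5\psi_l\,s^l.
\]
The map $\lambda+sQ\rho_*=\lambda+s(T-1)$ from $W\otimes H$ to $N_\QQ\cong W$ is $G$-equivariant. By Schur's lemma, it has the form $1\otimes\ell$. Thus each $\psi_l$ lies in $V$ and defines a linear form on $L$.

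\begin{lemma}\label{lem:minors}
We have $\psi_2((T-1)L)\subset27\,\ZZ[\frac12]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:positions}, $Q$ has rank one modulo $3$. Its $l\times l$ minors are therefore divisible by $3^{l-1}$, and so are the values of $\psi_l$ on $L$. Composing with $T$ replaces $s$ by $s+1$, so
\begin{equation}\label{eq:shift}
T^*\psi_2-\psi_2=3\psi_3+6\psi_4+10\psi_5.
\end{equation}
Each term on the right takes values in $27\,\ZZ[\frac12]$.
\end{proof}

\begin{lemma}\label{lem:thirty}
We have $\psi_2(\kappa(\gamma_0))\equiv\pm30\pmod{27\,\ZZ[\frac12]}$.
\end{lemma}

\begin{proof}
The class of $\kappa(\gamma_0)$ in $L/(T-1)L$ is unchanged by a homotopy of the Albanese map over $S^1$, so we may compute it with $\iota$. Cut $M$ and $\cJ$ open at $\theta=0$ and project to $J$. The image of $M$ lies in the preimage $J'$ of the $2$-skeleton of $(\RR/\ZZ)^5$. This is a union of subtori, stable under $T$ and $[-1]$. It is also a subcomplex for a product cell structure on $J$ with zero differentials, so $H_4(J',\ZZ)$ injects into $H_4(J,\ZZ)$. We may therefore choose a chain $\Sigma$ in $J'$ with boundary $\iota F-[-1]\iota F$. With a suitable orientation of $M$, the class $\kappa(\gamma_0)$ is represented by
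\[
T\bigl(\Sigma+\iota M-[-1]\iota M\bigr)-\Sigma.
\]
On $J'$, any product of three of the forms $d\bar\rho_i$ vanishes. Hence $T^*\psi_2=\psi_2$ there by \eqref{eq:shift}, and the value of $\psi_2$ on this cycle is $2\int_M\iota^*\psi_2$. For the same reason, we may replace $d\lambda$ by $A$ in $\psi_2$. Up to an overall sign, we get
\[
\iota^*\psi_2=\sum_{i<j}\frac{(\iota^*A)^3}{3!}\wedge Q_i\wedge Q_j\;d\rho_i\wedge d\rho_j.
\]

We integrate each term along the fibers of $(\rho_i,\rho_j)$ over the open unit square. These are $3$-tori in the chart at the line joining the nodes of $R_i$ and $R_j$. On them, $\iota^*A$ is closed, with periods $n_i$, $n_j$ and $\int_\gamma\iota^*A$, where $\gamma$ is the loop from the proof of Lemma~\ref{lem:positions}. Modulo $n_i$, $n_j$, $Q_i$ and $Q_j$, the last period equals $P_{ab}$ for either plane $\Pi_{ab}$ containing the line; call this vector $P(i,j)$. The orientations agree for all pairs, because $d\rho_i\wedge d\arg x_{R_i}$ is positive for the complex orientation. Thus
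\[
\int_M\iota^*\psi_2=\pm\sum_{i<j}\det\bigl(n_i,n_j,P(i,j),Q_i,Q_j\bigr).
\]

By \eqref{eq:n} and Lemma~\ref{lem:positions}, we have $\sum_in_i\wedge Q_i=3\sum_i(\epsilon_{i-1}+\epsilon_{i+1})\wedge\epsilon_i=0$. Squaring this identity shows that we may subtract $P$ from every $P(i,j)$. If $j=i\pm2$, we can use the plane $\Pi_{i-2,i+2}$. Then $P(i,j)-P=-n_i-Q_i$, and the determinant vanishes.

The five remaining terms are equal, since a cyclic shift of the basis is an even permutation. For $(i,j)=(2,3)$, we use the plane $\Pi_{\infty0}$. Put $u=\epsilon_4+\epsilon_0+\epsilon_1$, so that $P(2,3)-P=-u$. We have
\[
(Q_2-u)\wedge(Q_3-u)=(\epsilon_3-2\epsilon_2)\wedge(\epsilon_2-2\epsilon_3)=3\,\epsilon_2\wedge\epsilon_3.
\]
Modulo $\epsilon_2$ and $\epsilon_3$, we also have $n_2\equiv-\epsilon_1$ and $n_3\equiv-\epsilon_4$. Therefore
\[
\det(n_2,n_3,-u,Q_2,Q_3)=-3\det(\epsilon_1,\epsilon_4,\epsilon_0,\epsilon_2,\epsilon_3)=-3,
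\]
and $2\int_M\iota^*\psi_2=\pm30$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:segre}]
The operator $T$ is unipotent and $Q\neq0$, so $T$ has infinite order. Since $60\notin27\,\ZZ[\frac12]$, the second claim follows from Lemmas~\ref{lem:minors} and~\ref{lem:thirty}.
\end{proof}

\section{Infinite rank in every isogeny class}\label{sec:rank}

\subsection{A criterion}

Fix an algebraically closed field $k\subset\CC$ and the following data over $k$:
\begin{enumerate}
\item a non-isotrivial elliptic scheme $\cE$ over a smooth connected curve $S$;
\item an integer $n\geq1$ and an abelian variety $Y$ with $n+\dim Y=2r+1\geq3$;
\item a family $\cZ$ of homologically trivial integral $r$-cycles on $\cE^n\times Y$.
\end{enumerate}
An isogeny of elliptic curves will act diagonally on the first $n$ factors and trivially on $Y$. Write $E_\tau=\CC/(\ZZ+\ZZ\tau)$, and fix a nonzero holomorphic top form $\eta$ on $Y$. After shrinking $S$, we may assume that $j\colon S\to\mathbb{A}^1\setminus\{0,1728\}$ is \'etale.

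A local identification $\cE_s=E_\tau$ turns a period of $\cZ_s$ for $dz_1\wedge\dots\wedge dz_n\wedge\eta$ into a holomorphic function $\Phi(\tau)$. It is well defined up to polynomials of degree at most $n$, and it transforms with weight $-n$ when the identification is changed. By Bol's identity, $\Phi^{(n+1)}$ transforms with weight $n+2$. Hence
\[
h(s)=|\Phi^{(n+1)}(\tau)|\,(\operatorname{Im}\tau)^{(n+2)/2}
\]
is a well-defined continuous function on $S(\CC)$.

\begin{theorem}\label{thm:criterion}
Suppose that $h$ is not identically zero, and let $E$ be any elliptic curve over $k$. Then the cycles $\phi_*\cZ_s$, for $s\in S(k)$ and isogenies $\phi\colon\cE_s\to E$, span an infinite-dimensional subspace of $\cG(E^n\times Y)$.
\end{theorem}

For the proof, we assume that the span has finite dimension and show that $h=0$. Choose a finitely generated field $K\subset k$ over which the data (a)--(c), the curve $E$, and cycles forming a basis of the span are all defined. Then $\Aut(\CC/K)$ acts trivially on the span. The monodromy group of $\cE$ has finite index in $\SL_2(\ZZ)$, so it surjects onto $\SL_2(\ZZ/p^2)$ for all large primes $p$. Fix such a prime for which Theorem~\ref{thm:serre}(b) also holds.

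\subsection{Relations from Galois conjugation}

Let $R$ be the curve over $K$, possibly reducible, of triples $x=(s,s',\chi)$, where $s,s'\in S$ and $\chi\colon\cE_{s'}\to\cE_s$ is a cyclic isogeny of degree $p^2$. The map $x\mapsto j(s)$ is quasi-finite. Outside a finite subset of $\mathbb{A}^1$, which we discard, it is a covering of some degree $d$. On $X_x=\cE_s^n\times Y$, define the cycle
\[
Z_x=\chi_*\cZ_{s'}-[p]_*\cZ_s.
\]
Call $x$ \emph{good} if $\cE_s$ is isogenous to $E$ and $Z_x\in\cN(X_x)$. Let $O\subset\CC$ be the set of $j$-invariants of the curves related to $E$ by an isogeny of $p$-power degree. It is dense, because $\SL_2(\ZZ[1/p])$ is dense in $\SL_2(\RR)$.

\begin{lemma}\label{lem:good}
All but finitely many elements of $O$ lie under a good point of $R$.
\end{lemma}

\begin{proof}
With finitely many exceptions, an element of $O$ has the form $j(s)$, with a cyclic isogeny $\phi\colon\cE_s\to E$ of degree $p^l>1$. Let $\Lambda\subset T_pE$ be the image of $\phi$. Choose another lattice $\Lambda'\subset T_pE$ with cyclic quotient of order $p^l$ such that $\Lambda$ has index $p$ in $\Lambda+\Lambda'$. By the choice of $p$, some $\sigma\in\Aut(\CC/K)$ carries $\Lambda$ to $\Lambda'$. Put $s'=\sigma s$ and $\phi'=\sigma\phi$. Since $\Lambda/p\Lambda'$ is cyclic of order $p^2$, there is a point $x=(s,s',\chi)$ of $R$ with $\phi\chi=p\phi'$. Then
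\[
\phi_*Z_x=[p]_*(\sigma-1)\phi_*\cZ_s
\]
vanishes in $\cG(E^n\times Y)$. As $\phi_*$ is injective, $x$ is good.
\end{proof}

\begin{lemma}\label{lem:bounded}
There is an integer $m\geq1$ such that $m\,\nu(\Sigma)\in C(X_x)_\RR+H_\ZZ(X_x)$ whenever $x$ is good and $\partial\Sigma=Z_x$.
\end{lemma}

\begin{proof}
Choose $u\in\hat\ZZ^\times$ whose component at each prime $\ell$ has infinite order and generates $\mathbb{F}_\ell^\times$. By Theorem~\ref{thm:serre}(a), some $\sigma\in\Aut(\CC/K)$ acts on $T(E\times Y)$ by $u^c$. Let $x=(s,s',\chi)$ be good. The element $\sigma$ preserves every finite subgroup of $E$, so it fixes $j(s)$, and $\sigma^{d!}$ fixes $x$. The latter acts with finite order on the lattice $\Hom(\cE_s,E)$ of rank at most two, so its twelfth power acts trivially. Hence $\sigma^{12\,d!}$ acts on $TX_x$ by $u^e$, where $e=12c\,d!$.

The element $u^e-1$ is nonzero at every prime and is a unit at every prime $\ell>e+1$. It therefore generates an ideal $m\hat\ZZ$, with $m\geq1$ independent of $x$. We conclude by Lemma~\ref{lem:torsion}.
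\end{proof}

\subsection{Divided differences}

\begin{lemma}\label{lem:component}
There is an irreducible component of $R$ on which $h(s)=h(s')$.
\end{lemma}

\begin{proof}
Take a small disc in the upper half-plane whose $j$-image avoids the finite sets excluded above. Over this disc, $R$ consists of $d$ sheets. On each sheet, identify $\cE_s$ with $E_\tau$ and choose a continuous family of chains bounding $Z_x$. This defines a real-analytic function $\nu(\tau)$ and a holomorphic period $\Psi(\tau)$. We claim that, for each $\tau_0$ in the disc with $j(\tau_0)\in O$, we have $\Psi^{(n+1)}(\tau_0)=0$ on some sheet.

For small real $v$, put $X(v)=E_{\tau_0+v}^n\times Y$. The identity map of universal covers induces an isomorphism $\varphi_v\colon H_\RR(X(v))\to H_\RR(X(0))$. In the natural integral bases, its matrix entries are integer polynomials in $v$ of degree at most $n$. For rational $v$, it comes from a quasi-isogeny, so it carries $C(X(v))$ to $C(X(0))$. Let $\mu(v)$ be the image of $\varphi_v\,\nu(\tau_0+v)$ in $H_\RR(X(0))/C(X(0))_\RR$, and let $\Gamma$ be the image of $H_\ZZ(X(0))$, which is a lattice in this quotient. The holomorphic top form takes the value $\Psi(\tau_0+v)$ on $\mu(v)$. If $v\in p^{-l}\ZZ$ and the point of the sheet over $\tau_0+v$ is good, then Lemma~\ref{lem:bounded} gives
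\begin{equation}\label{eq:lattice}
\mu(v)\in m^{-1}p^{-nl}\,\Gamma.
\end{equation}

For large $l$ and each integer $0\leq a\leq(n+1)d$, Lemma~\ref{lem:good} provides a good point over $\tau_0+ap^{-l}$. At least $n+2$ of these points lie on one sheet. Passing to an infinite set of exponents $l$, we may assume that this sheet and the corresponding integers $a_0<\dots<a_{n+1}$ are fixed. Choose integers $c_i$ such that $\sum_ic_ia_i^j$ vanishes for $0\leq j\leq n$ but not for $j=n+1$. By Taylor's formula,
\[
\sum_ic_i\,\mu(a_ip^{-l})=p^{-(n+1)l}\Bigl(\frac{\sum_ic_ia_i^{n+1}}{(n+1)!}\,\mu^{(n+1)}(0)+o(1)\Bigr).
\]
By \eqref{eq:lattice}, the left side is either zero or has norm at least a constant times $p^{-nl}$. It therefore vanishes for large $l$. Thus $\mu^{(n+1)}(0)=0$, which proves the claim.

The points $\tau_0$ are dense in the disc, so the product of the functions $\Psi^{(n+1)}$ over the $d$ sheets is zero. Hence $\Psi^{(n+1)}$ vanishes identically on one sheet. By analytic continuation and Bol's identity, it vanishes on an irreducible component of $R$, for any choice of identifications. Choose them so that $\cE_s=E_\tau$, $\cE_{s'}=E_{p^2\tau}$ and $\chi(z)=z$. If $\Phi_1$ and $\Phi_2$ are periods of $\cZ$ near $s$ and $s'$, then we may take $\Psi(\tau)=\Phi_2(p^2\tau)-p^n\Phi_1(\tau)$. It follows that $\Phi_1^{(n+1)}(\tau)=p^{n+2}\Phi_2^{(n+1)}(p^2\tau)$, and so $h(s)=h(s')$.
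\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By the choice of $p$, the curve of pairs consisting of a point $s\in S$ and a cyclic subgroup of $\cE_s$ of order $p^2$ is irreducible. The component of Lemma~\ref{lem:component} maps to it by $x\mapsto(s,\ker\hat\chi)$, and the image omits only finitely many points. Define the finite set
\[
\mathcal{V}(\tau)=\{h(s)\mid s\in S(\CC),\ j(s)=j(\tau)\}.
\]
Then $\mathcal{V}(\tau)\subset\mathcal{V}(p^2\tau)$ for all $\tau$ outside a countable set. Clearly $\mathcal{V}$ is invariant under $\SL_2(\ZZ)$. This group and the matrix $\mathrm{diag}(p,p^{-1})$ generate $\SL_2(\ZZ[1/p])$ as a monoid, so $\mathcal{V}$ is constant on every $\SL_2(\ZZ[1/p])$-orbit that avoids the countable set.

Such an orbit is dense, so $h$ takes finitely many values on a dense subset of $S(\CC)$. Being continuous, it is constant. If the constant were nonzero, then $\log\operatorname{Im}\tau$ would be harmonic, which it is not. Hence $h=0$, contrary to the hypothesis.
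\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take the family of Proposition~\ref{prop:family}, and suppose first that $\partial_\tau^4\Phi$ is not identically zero. The curves isogenous to $E'$ have dense $j$-invariants. We can therefore find a point $s_0\in S(\CC)$ at which $\partial_\tau^4\Phi\neq0$ and $\cE'_{s_0}$ is isogenous to $E'$. The locus where $j(\cE'_s)=j(\cE'_{s_0})$ is a smooth curve defined over $k$, and $\cE$ is non-isotrivial on its component through $s_0$. Over a connected finite \'etale cover of this component, $\cE'$ becomes constant.

Push $\cZ$ forward by a fixed isogeny from this constant curve to $E'$. This multiplies the period by a nonzero constant. Theorem~\ref{thm:criterion} now applies with $n=3$ and $Y=E'^2$. It gives infinitely many cycles over $k$ that are linearly independent in $\cG(E^3\times E'^2)$. They lie in the summand $\Sym^3h^1(E)\otimes\Sym^2h^1(E')$, because diagonal isogenies commute with signed permutations.

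If $\partial_\tau^4\Phi$ is identically zero, then $\partial_{\tau'}^3\Phi$ is not. In that case, we exchange the roles of the two curves and apply Theorem~\ref{thm:criterion} with $n=2$ and $Y=E^3$.
\end{proof}

\end{document}
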